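\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\cantor}{2^{\mathbb N}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title[Profinite actions and Martin's conjecture]
{Profinite actions and Martin's conjecture \\ for countable-to-one functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the first part of Martin's conjecture for countable-to-one Borel functions: any countable-to-one Borel homomorphism $f$ from Turing equivalence to itself satisfies $f(x)\geq_T x$ on a cone. No uniformity or monotonicity is assumed. More generally, we show that every Borel Turing invariant function treats random joins in the way predicted by the conjecture. We also prove that every countable Borel equivalence relation on a standard probability space fails to be weakly universal, even for treeable relations, on some co-null set. This answers Thomas's question on the existence of strongly universal relations. These results follow from a rigidity theorem for actions with spectral gap: for every real $a$ there is a free profinite action of $\mathbb F_2$ such that almost every value of any non-trivial homomorphism from its orbit equivalence relation to Turing equivalence computes $a$.
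\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal R$ and $\mathcal S$ be countable Borel equivalence relations on standard Borel spaces $X$ and $Y$. A {\it homomorphism} from $\mathcal R$ to $\mathcal S$ is a map $X\rightarrow Y$ which sends equivalent points to equivalent points. When a countable-to-one Borel homomorphism exists, one says that $\mathcal R$ {\it weakly reduces} to $\mathcal S$. The relation $\mathcal S$ is {\it weakly universal} if every countable Borel equivalence relation weakly reduces to it. A basic example is Turing equivalence $\equiv_T$ on $\cantor$. Indeed, by \cite[Proposition 1.8]{DJK94} every countable Borel equivalence relation embeds into the orbit equivalence relation of the shift $\mathbb F_2\curvearrowright 2^{\mathbb F_2}$, and this action is computable.

An effective way to rule out weak reductions was found by Hjorth \cite{Hj05}. It applies when the target comes from a {\it modular} action, that is, an inverse limit of actions on countable sets. Hjorth showed that the shift of $\mathbb F_2$ does not weakly reduce to any such target. Kechris \cite{Ke05} and Epstein and Tsankov \cite{ET10} traced this phenomenon to spectral gap, and Ioana \cite{Io19} established it for translation actions with spectral gap on non-profinite compact groups.

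In this article we place the modular action in the domain, and find that spectral gap then gives information about homomorphisms into {\it arbitrary} targets. By weak universality it is enough to treat the target $\equiv_T$. This leads to a new case of Martin's conjecture (Corollary \ref{ctble}), and to proofs of two statements about weak universality which had been derived from that conjecture (Corollaries \ref{cone} and \ref{strong}).

Let us introduce the actions that we use. Let $\Gamma\cong\mathbb F_2$ be the finite index subgroup of $SL_2(\mathbb Z)$ generated by
$$\begin{pmatrix}1&2\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Fix a computable injection $\tau\mapsto p_\tau$ from the set $2^{<\N}$ of finite binary strings to the set of odd primes. For $a\in\cantor$, denote by $a|n$ its initial segment of length $n$, and put
$$G_a=\prod_{n\geq 0}SL_2(\mathbb Z/p_{a|n}\mathbb Z).$$
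Then $\Gamma$ is a dense subgroup of the profinite group $G_a$. The left translation action $\Gamma\curvearrowright G_a$ is free and modular, and is ergodic for the Haar measure $m_a$. Its orbit equivalence relation, denoted $\mathcal R_a$, is treeable. When $y\in G_a$ serves as an oracle, it is presented as the list of the primes $p_{a|n}$ together with the corresponding matrices. In particular, $a\leq_Ty$ and $gy\equiv_Ty$ for all $g\in\Gamma$. We write $x\oplus x'$ for the Turing join. Our main technical result is the following.

\begin{main}\label{maintech}
Let $a\in\cantor$ and let $\varphi:G_a\rightarrow\cantor$ be a measurable map such that $\varphi(gy)\equiv_T\varphi(y)$, for every $g\in\Gamma$ and almost every $y\in G_a$. Then the following hold:
\begin{enumerate}
\item Either $\varphi$ maps a co-null set into a single Turing degree, or $a\leq_T\varphi(y)$ for almost every $y\in G_a$.
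\item $\varphi(y')\leq_T\varphi(y)\oplus y\oplus y'$, for almost every $(y,y')\in G_a\times G_a$.
\end{enumerate}
\end{main}

Part (1) says that the parameter $a$ cannot be hidden. However $\mathcal R_a$ is placed inside Turing equivalence, almost every point of the copy computes $a$.

\begin{remark}
Translation actions on products of the groups $SL_2(\mathbb Z/p\mathbb Z)$ were used by Ioana in \cite{Io16}, where the set of primes is recovered from the Borel reducibility class of the orbit equivalence relation. That work concerns homomorphisms between free actions and analyzes the associated cocycles. A homomorphism into $\equiv_T$ has no associated cocycle with values in a countable group. The same difficulty arises for the non-free targets of \cite{Io19}, where it is overcome by using invariant partitions of the target. Here the target has no such partitions.
\end{remark}

We now turn to the applications. A {\it cone} is a set of the form $\{x\in\cantor\mid x\geq_Tz\}$. A function $f:\cantor\rightarrow\cantor$ is {\it Turing invariant} if it is a homomorphism from $\equiv_T$ to itself. For Borel Turing invariant functions $f$, Martin's conjecture makes two assertions (see the survey \cite{MSS16}):
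\begin{enumerate}
\item[(I)] Either the degree of $f(x)$ is constant on a cone, or $f(x)\geq_Tx$ on a cone.
\item[(II)] In the latter case, $f(x)$ is Turing equivalent on a cone to a fixed countable iterate of the Turing jump of $x$.
\end{enumerate}
The conjecture dates from the 1970s. Steel \cite{St82} and Slaman and Steel \cite{SS88} proved it for {\it uniformly} invariant functions, for which indices witnessing $f(x)\equiv_Tf(x')$ can be chosen to depend only on indices witnessing $x\equiv_Tx'$. Slaman and Steel also proved (I) for functions satisfying $f(x)\leq_Tx$, and (II) for order preserving functions. More recently, Lutz and Siskind \cite{LS23} proved (I) for order preserving functions, and for functions which preserve the filter generated by the cones.

Our next result applies to all Borel Turing invariant functions. Throughout, ``almost every $r\in\cantor$'' refers to the uniform product measure $\lambda$.

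\begin{main}\label{martin}
Let $f:\cantor\rightarrow\cantor$ be a Borel Turing invariant function. Then exactly one of the following holds:
\begin{enumerate}
\item For every $x$ in some cone, $f(x)\geq_Tx$ and $f(x\oplus r)\equiv_Tf(x)\oplus r$, for almost every $r\in\cantor$.
\item For every $x$ in some cone, $f(x\oplus r)\equiv_Tf(x)$, for almost every $r\in\cantor$.
\end{enumerate}
\end{main}

The iterates of the jump satisfy (1), and constant functions satisfy (2). A function satisfying (2) sends uncountably many degrees to a single one. We thus obtain:

\begin{mcor}\label{ctble}
Let $f:\cantor\rightarrow\cantor$ be a Borel Turing invariant function whose restriction to some cone is countable-to-one. Then $f(x)\geq_Tx$ on a cone.
\end{mcor}

In particular, (I) holds for every weak reduction of $\equiv_T$ to itself. To our knowledge, this is new even for injective $f$. In ZF+DC+AD, where the conjecture is usually stated, the same proofs give Theorem \ref{martin} and Corollary \ref{ctble} for all Turing invariant functions (see Remark \ref{AD}).

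We do not prove (I) in full. By Theorem \ref{martin}, what remains is to show that a function satisfying (2) has constant degree on a cone. Our method says nothing about such functions, since they are almost everywhere trivial for the measures that we use.

The last two corollaries concern weak universality. The equivalence of the first two conditions below was proved by Thomas \cite{Th09b} under the assumption of Martin's conjecture.

\begin{mcor}\label{cone}
For a Turing invariant Borel set $B\subset\cantor$, the following conditions are equivalent:
\begin{enumerate}
\item $B$ contains a cone.
\item The restriction of $\equiv_T$ to $B$ is weakly universal.
\item Every treeable countable Borel equivalence relation weakly reduces to the restriction of $\equiv_T$ to $B$.
\end{enumerate}
\end{mcor}

A countable Borel equivalence relation with an ergodic invariant probability measure is called {\it strongly universal} if its restriction to every co-null Borel set is universal for Borel reducibility. Thomas asked in \cite{Th09a} whether such a relation exists, and showed in \cite{Th09b} that Martin's conjecture implies a negative answer (see also \cite{MSS16}). We obtain a stronger conclusion without that assumption.

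\begin{mcor}\label{strong}
Let $\mathcal S$ be a countable Borel equivalence relation on a standard Borel space $X$, and let $\mu$ be any Borel probability measure on $X$. Then for almost every $a\in\cantor$ there is an $\mathcal S$-invariant Borel set $X_a\subset X$ with $\mu(X_a)=1$ such that every Borel homomorphism from $\mathcal R_a$ to $\mathcal S_{|X_a}$ maps a co-null set into a single class.

In particular, the treeable relation $\mathcal R_a$ does not weakly reduce to $\mathcal S_{|X_a}$, and strongly universal countable Borel equivalence relations do not exist.
\end{mcor}

For the same reason, no relation is universal treeable on every co-null set, and none is universal for modular actions on every co-null set.

\subsection{Comments on the proof of Theorem \ref{maintech}}
Fix a finite list $S$ of elements of $\Gamma$. For $s\in S$, some program computes $\varphi(sy)$ from $\varphi(y)$. Outside a set of small measure, this program is determined by the image of $y$ in a finite quotient of $G_a$. The same approximation is the starting point of \cite{Hj05,Ke05,ET10,Io19}. Since $\Gamma$ acts on the finite quotient, a machine with oracle $\varphi(y)$ can keep track of which program to use as it moves along any word in $S$. It thereby produces a tree of guesses for the values of $\varphi$ on the orbit of $y$.

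A typical long word meets the exceptional set, after which the guess may be wrong or undefined, and the machine cannot tell when this has happened. Nevertheless, spectral gap implies that for most $y$ the correct guesses contain a {\it thick} subtree, in which every vertex keeps most of its successors.

The machine now searches for thick subtrees on which its guesses follow a pattern that is periodic modulo some finite set of primes. Two thick subtrees have a thick intersection, so any pattern that it finds is followed by the true values of $\varphi$ along many paths. A second use of spectral gap shows that the pattern must then be a good approximation of $\varphi$. But reduction modulo primes which do not occur in $G_a$ is independent of $\varphi$. Hence a good approximation whose values are sufficiently spread out must involve many of the correct primes, and this reveals $a$. For part (2), we remove the errors from these approximations by repeated majority votes.

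The facts about expansion that we need are standard in the theory of expander graphs (see \cite{HLW06}). The bound for walks confined to a set is due to Ajtai, Koml\'os and Szemer\'edi \cite{AKS87}. The pruning and voting arguments come from fault tolerant computation \cite{vN56,Up94}. In the proof of Theorem \ref{martin} we pass from random joins to a cone by Borel determinacy, as Reimann and Slaman do in \cite{RS22}.

\subsection{Organization of the paper}
Section 2 contains the two lemmas on which Theorem \ref{maintech} rests, and Section 3 contains its proof. In Section 4 we deduce Theorem \ref{martin} and Corollaries \ref{ctble}, \ref{cone} and \ref{strong}.

\section{Ingredients for the proof of Theorem \ref{maintech}}

\subsection{Spectral gap and thick trees}
Let $q$ be odd. Suitable powers of the two generators of $\Gamma$ reduce modulo $q$ to the standard elementary matrices, so $\Gamma$ surjects onto $SL_2(\mathbb Z/q\mathbb Z)$. Consequently, $\Gamma$ has dense image in
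$$G(\Pi)=\prod_{p\in\Pi}SL_2(\mathbb Z/p\mathbb Z),$$
for every set $\Pi$ of odd primes. As $\Gamma$ has finite index in $SL_2(\mathbb Z)$, Selberg's theorem \cite{Se65} implies that the resulting Cayley graphs of $SL_2(\mathbb Z/q\mathbb Z)$ are expanders (see \cite[Chapter 4]{Lu94}). In other words, there is $c<1$ such that averaging over the identity, the two generators and their inverses has norm at most $c$ on the functions of mean zero on $SL_2(\mathbb Z/q\mathbb Z)$, for all odd $q$.

Fix $N$ with $c^N\leq 2^{-10}$. Let $S$ be the list of all $5^N$ products of $N$ of these five elements. Members of $S$ are always counted with multiplicity. For a probability measure preserving action $\Gamma\curvearrowright(Y,\mu)$, define
$$(PF)(y)=\frac{1}{|S|}\sum_{s\in S}F(sy).$$
We call the action {\it expanding} if $P$ has norm at most $2^{-10}$ on $L^2(Y)\ominus\mathbb C\one_Y$. Since locally constant functions are dense in $L^2(G(\Pi))$, the left translation action $\Gamma\curvearrowright G(\Pi)$ is expanding for every $\Pi$.

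For a word $w=(s_1,\dots,s_j)\in S^j$, put $|w|=j$ and $g_w=s_j\cdots s_1$, so that $g_{ws}=sg_w$. We write $v\subset w$ if $v$ is an initial segment of $w$, possibly empty or equal to $w$. The same notation is used for binary strings.

A {\it $\theta$-thick tree of height $L$} is a set $T$ of words of length at most $L$ which contains the empty word, is closed under initial segments, and satisfies
$$|\{s\in S\mid ws\in T\}|\geq(1-\theta)|S|,\quad\text{for all $w\in T$ with $|w|<L$.}$$
The intersection of two $\theta$-thick trees of height $L$ is a $2\theta$-thick tree of height $L$. For $A\subset Y$ and $y\in Y$, let
$$T_L(A,y)=\{w\mid |w|\leq L\text{ and }g_vy\in A\text{ for every }v\subset w\}.$$

\begin{lemma}\label{expand}
Let $\Gamma\curvearrowright(Y,\mu)$ be an expanding action, let $\theta\in[2^{-8},1/4]$, and let $A,B,D\subset Y$ be measurable sets.
\begin{enumerate}
\item If $\mu(B)\leq\theta/2$, then $\mu(\{P\one_B\geq\theta\})\leq\mu(B)/4$.
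\item If $\mu(D)\geq1-\theta/4$, then there is a measurable set $C\subset D$ with $\mu(C)\geq1-\theta/2$ such that $T_L(C,y)$ is $\theta$-thick, for all $y\in C$ and all $L$.
\item If $\mu(A)\leq1-3\theta$, then the set of $y$ for which $T_L(A,y)$ contains a $2\theta$-thick tree of height $L$ has measure at most $(1-\theta/2)^L$.
\end{enumerate}
\end{lemma}

We refer to a set $C$ as in (2) as a {\it $\theta$-core} of $D$.

\begin{proof}
Note that $2^{-10}\leq\theta/4$.

(1) We have $\|P\one_B-\mu(B)\|_2^2\leq(\theta/4)^2\mu(B)$. Since $P\one_B-\mu(B)\geq\theta/2$ on the set in question, Chebyshev's inequality gives the claim.

(2) Put $B_0=Y\setminus D$ and $B_{n+1}=B_0\cup\{P\one_{B_n}\geq\theta\}$. By induction, the sets $B_n$ increase. If $\mu(B_n)\leq\theta/2$, then (1) gives $\mu(B_{n+1})\leq\theta/4+\theta/8\leq\theta/2$. Hence $C=Y\setminus\bigcup_nB_n$ is a subset of $D$ of measure at least $1-\theta/2$. If $y\in C$, then $P\one_{B_n}(y)<\theta$ for all $n$, and so $P\one_C(y)\geq1-\theta$. This says that $sy\in C$ for at least $(1-\theta)|S|$ members $s$ of $S$, which proves (2).

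(3) Let $Q=\one_AP\one_A$, where $\one_A$ acts by multiplication, and let $E$ be the orthogonal projection onto the constants. Since $\|\one_AE\one_A\|=\mu(A)$ and $\|P-E\|\leq\theta/4$, we get
$$\|Q\|\leq1-3\theta+\theta/4\leq(1-2\theta)(1-\theta/2).$$
The number $(Q^L\one_A)(y)$ is the proportion of words of length $L$ which belong to $T_L(A,y)$. On the set in question it is at least $(1-2\theta)^L$. As $\int Q^L\one_A\,\text{d}\mu\leq\|Q\|^L$, Markov's inequality finishes the proof.
\end{proof}

\subsection{Enumerating periodic approximations}
From now until the end of Section 3, we fix $a$ and $\varphi$ as in Theorem \ref{maintech}. After a change on a null set, we may assume that $\varphi$ is Borel. We denote by $\Phi_e$ the Turing functional with index $e$.

For $\sigma\in2^{<\N}$, let $G_\sigma$ be the finite group $G(\{p_\tau\mid\tau\subset\sigma\})$. A subscript $\sigma$ denotes the image in $G_\sigma$ of an element of $\Gamma$, of $G_{\sigma'}$ when $\sigma\subset\sigma'$, or of $G_a$ when $\sigma\subset a$. We use repeatedly that a measurable map from $G_a$ to a countable set agrees, outside a set of arbitrarily small measure, with a function of $y_\sigma$, provided that $\sigma\subset a$ is long enough. In particular, for every $k\geq1$ we can fix a string $\sigma_k\subset a$ of length at least $k$ and a map $h_k:G_{\sigma_k}\rightarrow\{0,1\}^k$ such that
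\begin{equation}\label{Dk}
D_k=\{y\in G_a\mid\varphi(y)|k=h_k(y_{\sigma_k})\}\quad\text{satisfies}\quad m_a(D_k)\geq1-2^{-11}/k.
\end{equation}
No effectiveness is required of this choice.

Now let $\sigma\in2^{<\N}$ be arbitrary, and let $\rho$ be the longest common initial segment of $\sigma$ and $a$. The primes which occur in both $G_a$ and $G_\sigma$ are those which occur in $G_\rho$. Therefore, the closure of the diagonal image of $\Gamma$ in $G_a\times G_\sigma$ is the open subgroup
\begin{equation}\label{K}
K_\sigma=\{(u,b)\in G_a\times G_\sigma\mid u_\rho=b_\rho\}.
\end{equation}
This group is naturally identified with $G(\Pi)$, where $\Pi$ consists of the primes occurring in $G_a$ or in $G_\sigma$. It follows that the diagonal action of $\Gamma$ on each of the finitely many cosets $K_\sigma z$, endowed with normalized Haar measure, is expanding.

A {\it pattern} is a triple $t=(\sigma,k,h)$, where $\sigma\in2^{<\N}$, $k\geq1$ and $h:G_\sigma\rightarrow\{0,1\}^k$. Its {\it agreement at} $y\in G_a$ is the number
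$$\text{ag}_y(t)=m_{K_\sigma}\big(\{(u,b)\in K_\sigma\mid\varphi(uy)|k=h(b)\}\big),$$
where $m_{K_\sigma}$ is the Haar probability measure of $K_\sigma$. For $k\geq1$ and $y\in G_a$, define the pattern
$$t_{k,y}=\big(\sigma_k,\;k,\;b\mapsto h_k(b\,y_{\sigma_k})\big).$$

\begin{lemma}\label{enum}
For every $y$ in some set of positive measure $Y_0\subset G_a$, there is a set of patterns $W_y$ which is computably enumerable in $\varphi(y)$ and has the following properties:
\begin{enumerate}
\item $\text{\rm ag}_y(t)>31/32$, for every $t\in W_y$.
\item $t_{k,y}\in W_y$, for infinitely many $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=2^{-8}$. For $s\in S$, the least index of a functional which computes $\varphi(sy)$ from $\varphi(y)$ is an almost everywhere defined measurable function of $y$. Hence we can find $\tau\subset a$, a map $e:G_\tau\times S\rightarrow\N$ and a Borel set $D\subset G_a$ with $m_a(D)\geq1-\theta/8$ such that
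\begin{equation}\label{rule}
\Phi_{e(y_\tau,s)}(\varphi(y))=\varphi(sy),\quad\text{for all $y\in D$ and $s\in S$.}
\end{equation}

Given $y\in G_a$, define partial functions $x^y_w$ on $\N$ by recursion on the word $w$:
$$x^y_\emptyset=\varphi(y),\qquad x^y_{ws}=\Phi_{e((g_wy)_\tau,s)}(x^y_w).$$
Here a computation diverges if it asks its oracle for an undefined value. The map $e$ and the element $y_\tau$ are finite objects, and $(g_wy)_\tau=(g_w)_\tau\,y_\tau$. Thus, for each $y$, the map $(w,i)\mapsto x_w^y(i)$ is partial computable in $\varphi(y)$. By \eqref{rule} and induction on $|w|$,
\begin{equation}\label{correct}
x^y_w=\varphi(g_wy),\quad\text{for all $L$ and all $w\in T_L(D,y)$.}
\end{equation}

Fix a computable numbering $t\mapsto j(t)\in\N$ of all patterns, without repetitions. For $t=(\sigma,k,h)$, let $L(t)$ be the least integer $L$ with $|G_\sigma|(1-\theta/2)^L\leq2^{-j(t)}$. Say that $y$ {\it accepts} $t$ if there is a $\theta$-thick tree $T$ of height $L(t)$ such that
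$$\text{$x^y_w$ is defined on $\{0,\dots,k-1\}$ and $x^y_w|k=h((g_w)_\sigma)$, for every $w\in T$.}$$
For a given $t$ there are finitely many trees to try, and each requires finitely many computations to halt with prescribed outputs. So the set of patterns accepted by $y$ is computably enumerable in $\varphi(y)$. Let $C$ be a $\theta$-core of $D$.

\smallskip
{\bf Claim.} For every pattern $t$, the set of $y\in C$ which accept $t$ and satisfy $\text{ag}_y(t)\leq31/32$ has measure at most $2^{-j(t)}$.

\smallskip
{\it Proof of the claim.} Write $t=(\sigma,k,h)$ and $L=L(t)$, and let
$$A=\{(u,b)\in G_a\times G_\sigma\mid\varphi(u)|k=h(b)\}.$$
Then $\text{ag}_y(t)$ is the relative measure of $A$ in the coset $K_\sigma(y,1)$. Let $Z$ be the set of $z\in G_a\times G_\sigma$ such that $A$ has relative measure at most $31/32$ in $K_\sigma z$, and $T_L(A,z)$ contains a $2\theta$-thick tree of height $L$. Since $31/32\leq1-3\theta$, Lemma \ref{expand}(3), applied to each coset, shows that $Z$ has measure at most $(1-\theta/2)^L$. As $G_a\times\{1\}$ has measure $1/|G_\sigma|$, we get
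$$m_a(\{y\mid(y,1)\in Z\})\leq|G_\sigma|(1-\theta/2)^L\leq2^{-j(t)}.$$

Suppose that $y\in C$ accepts $t$, as witnessed by $T$, and that $\text{ag}_y(t)\leq31/32$. The tree $T'=T\cap T_L(C,y)$ is $2\theta$-thick. For $w\in T'$, \eqref{correct} gives
$$\varphi(g_wy)|k=x^y_w|k=h((g_w)_\sigma),$$
that is, $g_w(y,1)\in A$. Hence $T'\subset T_L(A,(y,1))$, and so $(y,1)\in Z$. This proves the claim.

\smallskip
By the claim and the Borel--Cantelli lemma, almost every $y\in C$ accepts only finitely many patterns $t$ with $\text{ag}_y(t)\leq31/32$. For such $y$, let $W_y$ be the set of all other patterns accepted by $y$. Removing finitely many elements does not affect computable enumerability, so $W_y$ is computably enumerable in $\varphi(y)$. It satisfies (1) by definition.

By \eqref{Dk} we have $m_a(D\cap D_k)\geq1-\theta/4$, so $D\cap D_k$ has a $\theta$-core $C_k$. If $y\in C_k$ and $w\in T_L(C_k,y)$, then \eqref{correct} and the definition of $D_k$ give
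$$x^y_w|k=\varphi(g_wy)|k=h_k((g_w)_{\sigma_k}\,y_{\sigma_k}).$$
Taking $L=L(t_{k,y})$, we see that every $y\in C_k$ accepts $t_{k,y}$. Therefore (2) holds for almost every $y\in C\cap\limsup_kC_k$. Since $C$ and all the $C_k$ have measure at least $1-\theta/2$, this set has measure at least $1-\theta$.
\end{proof}

\section{Proof of Theorem \ref{maintech}}

We keep the notation of Section 2, and let $Y_0$ and $W_y$ be given by Lemma \ref{enum}.

\subsection{Proof of part (1)}
If $\varphi_*m_a$ has an atom $x$, then $\{y\mid\varphi(y)\equiv_Tx\}$ is non-null and essentially $\Gamma$-invariant, hence co-null by ergodicity. We may thus assume that $\varphi_*m_a$ has no atoms. By compactness of $\cantor$, this implies that
\begin{equation}\label{diffuse}
\lim_{k\rightarrow\infty}\;\max_{\xi\in\{0,1\}^k}m_a(\{y\mid\varphi(y)|k=\xi\})=0.
\end{equation}

For a pattern $t=(\sigma,k,h)$, define the rational number
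$$\beta(t)=\max_{\xi\in\{0,1\}^k}\frac{|h^{-1}(\xi)|}{|G_\sigma|}.$$
It is computable from $t$, and does not change when $h$ is composed with a translation. By \eqref{Dk} and \eqref{diffuse}, we have
\begin{equation}\label{beta}
\lim_{k\rightarrow\infty}\beta(t_{k,y})=0,\quad\text{for every $y\in G_a$.}
\end{equation}

Let $\rho$ be the longest common initial segment of $\sigma$ and $a$. By \eqref{K}, if $(u,b)$ is distributed according to $m_{K_\sigma}$, then conditionally on $u$, the element $b$ is uniformly distributed on a fiber of $G_\sigma\rightarrow G_\rho$. This fiber has $|G_\sigma|/|G_\rho|$ elements, and $h$ takes the value $\varphi(uy)|k$ on at most $\beta(t)|G_\sigma|$ of them. Therefore,
\begin{equation}\label{indep}
\text{ag}_y(t)\leq\beta(t)\,|G_\rho|,\quad\text{for every $y\in G_a$.}
\end{equation}

Let $y\in Y_0$. The following procedure computes $a$ from $\varphi(y)$. On input $n$, enumerate $W_y$ until a pattern $t=(\sigma,k,h)$ appears for which $\sigma$ has length at least $n$ and
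$$\beta(t)\,|G_{\sigma|n}|\leq1/2.$$
Then output $\sigma|n$.

The search terminates by Lemma \ref{enum}(2) and \eqref{beta}, because $\sigma_k|n=a|n$ for all $k\geq n$. For the pattern that is found, Lemma \ref{enum}(1) and \eqref{indep} give $\beta(t)|G_\rho|>1/2$, and hence $|G_\rho|>|G_{\sigma|n}|$. As $\rho$ and $\sigma|n$ are both initial segments of $\sigma$, we get $\sigma|n\subset\rho\subset a$. So the output is $a|n$.

Thus, the set $\{y\mid a\leq_T\varphi(y)\}$ contains $Y_0$. It is essentially $\Gamma$-invariant, hence co-null.\qed

\subsection{Proof of part (2)}
Fix $y\in Y_0$ and put $o=\varphi(y)\oplus y$. Recall that $a\leq_To$. We will show that $\varphi(u)\leq_To\oplus u$ for a non-null set of $u\in G_a$. This suffices: by Fubini's theorem the set of pairs satisfying (2) is then non-null, and it is essentially invariant under the ergodic action $\Gamma\times\Gamma\curvearrowright G_a\times G_a$.

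Given $k\geq 1$, the oracle $o$ can find a pattern $(\sigma,k',h)\in W_y$ with $\sigma\subset a$ and $k'\geq k$, since such patterns exist by Lemma \ref{enum}(2). Define
$$\psi_k:G_a\rightarrow\{0,1\}^k,\qquad\psi_k(u)=h(u_\sigma\,y_\sigma^{-1})|k.$$
The map $\psi_k$ is described by a finite table, which is computable from $o$ uniformly in $k$. Since $\sigma\subset a$, we have $K_\sigma=\{(u,u_\sigma)\mid u\in G_a\}$. Lemma \ref{enum}(1) and the right invariance of $m_a$ then show that
\begin{equation}\label{Ek}
E_k=\{u\in G_a\mid\psi_k(u)\neq\varphi(u)|k\}\quad\text{satisfies}\quad m_a(E_k)<1/32.
\end{equation}

Next, we use the analogue of \eqref{rule} for the opposite direction. Choose $\tau\subset a$, a map $e':G_\tau\times S\rightarrow\N$ and a Borel set $D'$ with $m_a(D')\geq31/32$ such that $\Phi_{e'(u_\tau,s)}(\varphi(su))=\varphi(u)$, for all $u\in D'$ and $s\in S$. For $u\in G_a$, define Turing functionals by
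$$\Psi_{u,\emptyset}=\text{id},\qquad\Psi_{u,ws}=\Psi_{u,w}\circ\Phi_{e'((g_wu)_\tau,s)}.$$
An index of $\Psi_{u,w}$ is computable from $u_\tau$ and $w$. By induction on $|w|$,
\begin{equation}\label{back}
\Psi_{u,w}(\varphi(g_wu))=\varphi(u),\quad\text{for all $n$ and all $w\in T_n(D',u)$.}
\end{equation}

Say that a string $\xi\in\{0,1\}^n$ is {\it $k$-elected at $u$} if there is a $\frac14$-thick tree $T$ of height $n$ with the following property. For every $w\in T$ of length $n$ and every $i<n$, the functional $\Psi_{u,w}$ with the finite oracle $\psi_k(g_wu)$ and input $i$ outputs $\xi(i)$ within $k$ steps, making only oracle queries smaller than $k$. Let $U_{n,k}$ be the set of $u$ at which some string of length $n$ is $k$-elected. Whether $\xi$ is $k$-elected at $u$ can be decided from the table of $\psi_k$, the coordinates of $u$ on which $\psi_k$ depends, and $u_\tau$. Hence $U_{n,k}$ is clopen, and its measure is a rational number which $o$ computes uniformly in $n$ and $k$.

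\smallskip
{\bf Claim 1.} For every $n$ there is $k$ such that $m_a(U_{n,k})\geq3/4$.

\smallskip
{\it Proof of Claim 1.} By \eqref{Ek}, $m_a(D'\setminus E_k)\geq15/16$. So $D'\setminus E_k$ has a $\frac14$-core $C_k'$, of measure at least $7/8$. Let $F_k$ be the set of $u$ such that, for some $w\in T_n(D',u)$ and $i<n$, the computation of $\Psi_{u,w}(\varphi(g_wu))(i)$ takes more than $k$ steps or makes an oracle query which is at least $k$. For each $u$ there are finitely many such computations, and they all halt by \eqref{back}. Thus, the sets $F_k$ decrease to the empty set. If $u\in C_k'\setminus F_k$, then the tree $T_n(C_k',u)$ witnesses that $\varphi(u)|n$ is $k$-elected at $u$. Any $k$ with $m_a(F_k)\leq1/8$ is therefore as required.

\smallskip
Let $C'$ be a $\frac14$-core of $D'$.

\smallskip
{\bf Claim 2.} For all $n$ and $k$, the set of $u\in C'$ at which a string $\xi\in\{0,1\}^n$ other than $\varphi(u)|n$ is $k$-elected has measure at most $4^{-n}$.

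\smallskip
{\it Proof of Claim 2.} Put $B_0=E_k$ and $B_{i+1}=\{P\one_{B_i}\geq1/4\}$. By \eqref{Ek} and Lemma \ref{expand}(1), we have $m_a(B_n)\leq4^{-n}$. Let $u$ and $\xi$ be as in the claim, and let $T$ witness the election. The tree $T'=T\cap T_n(C',u)$ is $\frac12$-thick. If $w\in T'$ has length $n$, then $g_wu\in E_k$. Indeed, otherwise $\psi_k(g_wu)$ would be an initial segment of $\varphi(g_wu)$, and \eqref{back} would give $\xi=\varphi(u)|n$. By downward induction on $|w|$, it follows that $g_wu\in B_{n-|w|}$ for every $w\in T'$. In particular, $u\in B_n$, which proves the claim.

\smallskip
Let $k(n)$ be the least $k$ as in Claim 1. The function $n\mapsto k(n)$ is computable from $o$. The set $C'\cap\limsup_nU_{n,k(n)}$ has measure at least $5/8$. By Claim 2 and the Borel--Cantelli lemma, for almost every $u$ in this set there is $n_0$ such that, for $n\geq n_0$, no string of length $n$ other than $\varphi(u)|n$ is $k(n)$-elected at $u$. To compute $\varphi(u)(i)$ from $o\oplus u$, search for $n>\max\{n_0,i\}$ and a string $\xi$ of length $n$ which is $k(n)$-elected at $u$, and output $\xi(i)$. The search terminates because $u\in U_{n,k(n)}$ for infinitely many $n$. Hence $\varphi(u)\leq_To\oplus u$.\qed

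\section{Proofs of Theorem \ref{martin} and Corollaries \ref{ctble}, \ref{cone} and \ref{strong}}

Call a subset of $\cantor$ {\it cofinal} if it meets every cone. We use two classical results.
\begin{itemize}
\item {\it Martin's cone theorem} \cite{Ma68,Ma75}. A Turing invariant Borel set either contains a cone or is disjoint from one. In particular, it contains a cone if it is cofinal.
\item {\it Sacks's theorem} \cite{Sa63}, in relativized form. If $x,x'\in\cantor$ and $x\leq_Tx'\oplus r$ for a non-null set of $r\in\cantor$, then $x\leq_Tx'$.
\end{itemize}
The sets to which we apply the cone theorem are Borel, because Borel sets are closed under the quantifier ``for almost every $r$'' (see \cite[Theorem 17.25]{Ke95}).

\subsection{Proof of Theorem \ref{martin}}
The two alternatives are incompatible. If both held, then for $x$ in a cone we would have $r\leq_Tf(x)$ for almost every $r$, although $f(x)$ computes only countably many reals.

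Call $z\in\cantor$ {\it inert} if $f(z\oplus r)\equiv_Tf(z\oplus r')$ for almost every $(r,r')$. By Fubini's theorem, this means that the degree of $f(z\oplus r)$ is almost everywhere constant. The set of inert reals is Borel and Turing invariant.

We first transfer Theorem \ref{maintech} from $G_z$ to $\cantor$. Let $N_n$ be the order of the $n$-th factor of $G_z$. For $y\in G_z$, let $d_n(y)\in\{0,\dots,N_n-1\}$ be the position of the $n$-th coordinate of $y$ in the lexicographic order of that factor. Let $\kappa(y)\in\cantor$ be the binary expansion of
$$\sum_{n\geq0}\frac{d_n(y)}{N_0N_1\cdots N_n}.$$
This number is uniformly distributed in $[0,1]$, so $\kappa$ is well defined almost everywhere and $\kappa_*m_z=\lambda$. When the number is irrational, its two expansions compute each other relative to $z$. Thus, $z\oplus\kappa(y)\equiv_Ty$ for almost every $y$. It follows that $\varphi(y)=f(z\oplus\kappa(y))$ satisfies the hypothesis of Theorem \ref{maintech} with $a=z$. We conclude that
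\begin{equation}\label{one}
\text{if $z$ is not inert, then $z\leq_Tf(z\oplus r)$ for almost every $r$,}
\end{equation}
and that, for every $z$,
\begin{equation}\label{two}
f(z\oplus r')\leq_Tf(z\oplus r)\oplus z\oplus r\oplus r',\quad\text{for almost every $(r,r')$.}
\end{equation}
By the cone theorem, one of the following two cases occurs.

\smallskip
{\bf Case 1.} Every real in some cone is inert.

\smallskip
Let $z$ be inert. If $(r_0,r_1)$ has distribution $\lambda\times\lambda$, then both $r_0$ and $r_0\oplus r_1$ have distribution $\lambda$. Hence $f(z\oplus r_0\oplus r_1)\equiv_Tf(z\oplus r_0)$ for almost every $(r_0,r_1)$. By Fubini's theorem there is $r_0$ such that $x=z\oplus r_0$ satisfies $f(x\oplus r)\equiv_Tf(x)$ for almost every $r$. The set of $x$ with this property is therefore cofinal. It is Borel and Turing invariant, so it contains a cone, and (2) holds.

\smallskip
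{\bf Case 2.} Some cone contains no inert real.

\smallskip
Let $z$ belong to this cone. For every $r_0$, the real $z\oplus r_0$ is not inert. So \eqref{one} and Fubini's theorem give
$$z\oplus r_0\leq_Tf(z\oplus r_0\oplus r_1),\quad\text{for almost every $(r_0,r_1)$.}$$
The degree of the right side is symmetric in $r_0$ and $r_1$. Hence it also bounds $z\oplus r_1$, for almost every $(r_0,r_1)$. Thus, $x=z\oplus r_0\oplus r_1$ satisfies $x\leq_Tf(x)$ for almost every $(r_0,r_1)$. This shows that the Turing invariant Borel set $\{x\mid x\leq_Tf(x)\}$ is cofinal, so it contains a cone $\mathcal C$.

Now let $z\in\mathcal C$ and put $F(r)=f(z\oplus r)$. Then $z\oplus r\leq_TF(r)$ for every $r$, and \eqref{two} becomes
$$F(r')\leq_TF(r)\oplus r',\quad\text{for almost every $(r,r')$.}$$
We apply this to the pairs $(r_2,r_0)$, $(r_0\oplus r_1,r_2)$, $(r_2,r_0\oplus r_1)$ and $(r_0,r_2)$. Each has distribution $\lambda\times\lambda$ when $r_0,r_1,r_2$ are independent with distribution $\lambda$. So for almost every $(r_0,r_1,r_2)$ we get
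\begin{align*}
F(r_0)&\leq_TF(r_2)\oplus r_0\leq_TF(r_0\oplus r_1)\oplus r_2,\\
F(r_0\oplus r_1)&\leq_TF(r_2)\oplus r_0\oplus r_1\leq_TF(r_0)\oplus r_1\oplus r_2.
\end{align*}
By the theorems of Fubini and Sacks, we may remove $r_2$ from the comparison of the first and last terms in each line. Since also $r_1\leq_TF(r_0\oplus r_1)$, we obtain
$$F(r_0\oplus r_1)\equiv_TF(r_0)\oplus r_1,\quad\text{for almost every $(r_0,r_1)$.}$$
Hence there is $r_0$ such that $x=z\oplus r_0$ satisfies $f(x\oplus r)\equiv_Tf(x)\oplus r$ for almost every $r$. The set of $x$ with this property is cofinal, Borel and Turing invariant, so it contains a cone. On the intersection of that cone with $\mathcal C$, alternative (1) holds.\qed

\subsection{Proof of Corollary \ref{ctble}}
Suppose that alternative (2) of Theorem \ref{martin} holds. Choose $x$ in the cone given by (2) such that $f$ is countable-to-one on the cone above $x$. Then $f$ sends uncountably many reals $x\oplus r$ into the Turing degree of $f(x)$, which is countable. This is a contradiction, so alternative (1) holds.\qed

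\begin{remark}\label{AD}
The assumption that $f$ is Borel was used only to ensure measurability and to apply the cone theorem. In ZF+DC+AD, every set of reals is measurable and the cone theorem holds for every Turing invariant set. In that theory, the above proofs therefore apply to all Turing invariant functions.
\end{remark}

\subsection{Proof of Corollary \ref{cone}}
If $B$ contains the cone above $z$, then $x\mapsto z\oplus x$ is an injective Borel homomorphism from $\equiv_T$ to its restriction to $B$. As $\equiv_T$ is weakly universal, (1) implies (2). Clearly, (2) implies (3).

Assume (3) and let $a\in\cantor$. Since $\mathcal R_a$ is treeable, there is a countable-to-one Borel homomorphism $\varphi:G_a\rightarrow B$ from $\mathcal R_a$ to $\equiv_T$. The preimage under $\varphi$ of any Turing degree is countable, hence null. By Theorem \ref{maintech}(1), $a\leq_T\varphi(y)$ for some $y$. Thus, $B$ is cofinal, and the cone theorem gives (1).\qed

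\subsection{Proof of Corollary \ref{strong}}
As recalled in the introduction, there is an injective Borel homomorphism $\iota:X\rightarrow\cantor$ from $\mathcal S$ to $\equiv_T$. For $a\in\cantor$, define the $\mathcal S$-invariant Borel set
$$X_a=\{x\in X\mid a\not\leq_T\iota(x)\}.$$
Each $\iota(x)$ computes only countably many reals. By Fubini's theorem, the Borel set $\{(x,a)\mid a\leq_T\iota(x)\}$ is $(\mu\times\lambda)$-null. Hence $\mu(X_a)=1$ for almost every $a$.

Let $\alpha:G_a\rightarrow X_a$ be a Borel homomorphism from $\mathcal R_a$ to $\mathcal S_{|X_a}$. No value of $\iota\circ\alpha$ computes $a$. By Theorem \ref{maintech}(1), $\iota\circ\alpha$ maps a co-null set into a single Turing degree. As this degree is countable and $\iota$ is injective, $\alpha^{-1}(\{x\})$ is non-null for some $x\in X_a$. The preimage of the $\mathcal S$-class of $x$ is then non-null and $\Gamma$-invariant, and therefore co-null.

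In particular, $\alpha$ is not countable-to-one. So $\mathcal R_a$ does not weakly reduce to $\mathcal S_{|X_a}$. Since Borel reductions between countable Borel equivalence relations are countable-to-one, $\mathcal S_{|X_a}$ is not universal.\qed

\end{document}
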